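\documentclass[11pt]{article}
\usepackage{times}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}

\newcommand\eps{\varepsilon}
\newcommand\tO{\widetilde O}
\newcommand\cA{\mathcal A}
\newcommand\rank{\operatorname{rank}}
\newcommand\sd{\mathbin{\triangle}}

\begin{document}
\title{Deterministic Edge Connectivity in Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the edge connectivity $\lambda$ of a simple undirected graph with $n$ vertices and $m$ edges, together with a minimum cut, can be computed deterministically in $O(m)$ time. The best previous deterministic bound was $O(m\log^2 n\,(\log\log n)^2)$, obtained by Henzinger, Rao, and Wang by refining the near-linear time algorithm of Kawarabayashi and Thorup.

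The algorithm has two independent parts. The first is an optimal form of the Kawarabayashi--Thorup contraction. In $O(m)$ time, it contracts a simple graph of minimum degree $\delta$ to $O(n/\delta)$ vertices and $O(n)$ edges, preserving all non-trivial near-minimum cuts. It uses no diffusions, flows, or expander decompositions.

The second part finds a minimum cut of a multigraph in $O(m+\lambda^2 n)$ time. This removes the logarithmic factor from Gabow's bound of 1991.
\end{abstract}

\section{Introduction}
All graphs in this paper are undirected and unweighted. A \emph{multigraph} may have parallel edges, and a \emph{simple graph} may not. A \emph{cut} is given by a vertex set $S$ other than $\emptyset$ and $V$. Its edges, denoted $\partial S$, are those with exactly one end in $S$, and its \emph{size} is $|\partial S|$. The least size of a cut is the \emph{edge connectivity} $\lambda$, and a cut of this size is a \emph{min-cut}. A cut is \emph{trivial} if $S$ or its complement is a single vertex. The trivial cuts show that $\lambda$ is at most the minimum degree $\delta$. We assume throughout that the input is connected and has $n\geq 2$ vertices and $m$ edges.

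We determine the deterministic time complexity of finding a min-cut in a simple graph: it is linear.

\subsection{Previous work}
In 1991, Gabow \cite{Gab95} gave a matroid algorithm which, after the sparsification of Nagamochi and Ibaraki \cite{NI92}, runs in $O(m+\lambda^2 n\log(n/\lambda))$ time on simple graphs and in $O(m+\lambda^2 n\log n)$ time on multigraphs.

The first deterministic near-linear bound for all $\lambda$ is due to Kawarabayashi and Thorup \cite{KT19}. They used PageRank to contract a simple graph to $\tO(n/\delta)$ vertices and $\tO(n)$ edges without losing any non-trivial min-cut, and then ran Gabow's algorithm. They estimated the total time at $O(m\log^{12}n)$. Henzinger, Rao, and Wang \cite{HRW20} replaced PageRank by local flows and obtained $O(m\log^2 n\,(\log\log n)^2)$. To our knowledge, this has remained the best deterministic bound. Lo, Schmidt, and Thorup \cite{LST21} reduced the contracted graph to $O(n/\delta)$ vertices and $O(n)$ edges in $\tO(m)$ time, and Saranurak \cite{Sar21} gave a short $m^{1+o(1)}$ time construction from expander decompositions. For weighted graphs, Li \cite{Li21} obtained deterministic $m^{1+o(1)}$ time, and Henzinger, Li, Rao, and Wang \cite{HLRW24} obtained $\tO(m)$.

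Linear time was known when $\lambda$ is bounded by a constant. As a consequence of his algorithm for lean tree decompositions, Korhonen \cite{Kor25} can test $k$-edge-connectivity deterministically in $k^{O(k^2)}n+O(m)$ time.

Monte Carlo algorithms have been faster. Karger \cite{Kar00} found a min-cut of a weighted graph in $O(m\log^3 n)$ time. He packed spanning trees so that one of them has at most two edges in the min-cut, and then searched each tree for the best such cut. Gawrychowski, Mozes, and Weimann \cite{GMW20} improved this to $O(m\log^2 n)$. For simple graphs, Ghaffari, Nowicki, and Thorup \cite{GNT20} used random 2-out contractions to get $O(\min\{m\log n,\ m+n\log^3 n\})$. Very recently, Gholami and Hajiaghayi \cite{GH26} handled weighted graphs with success probability $2/3$ in time $O((m+n)2^{O(\log^* n)})$, or in time $O(m+n\log^{(h)}n)$ for any fixed $h$. None of these algorithms can tell whether its answer is correct.

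\subsection{Main results}
\begin{theorem}\label{thm:main}
A min-cut of a simple graph with $m$ edges can be found deterministically in $O(m)$ time.
\end{theorem}

The model is the standard word RAM. The constant hidden in the bound is very large, and we have made no attempt to reduce it. We do not obtain linear time for multigraphs of unbounded connectivity, for weighted graphs, or for the cactus of all min-cuts.

\subsection{Technical results}
When we contract edges, we identify their ends and discard the resulting loops. A cut is \emph{preserved} if none of its edges is contracted. Our first technical result removes all logarithmic factors, from both the time and the size, in the contraction theorems of \cite[Theorems 1 and 3]{KT19}.

\begin{theorem}\label{thm:contract}
Let $G$ be a simple graph with $n$ vertices, $m$ edges, minimum degree $\delta$, and (unknown) edge connectivity $\lambda$, and let $\eps\in(0,1]$. In deterministic $O(m)$ time, we can contract $G$ to a multigraph with $O(n/(\eps\delta))$ vertices and $O(n/\eps)$ edges that preserves every non-trivial cut of size at most $\lambda+(1-\eps)\delta$.
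\end{theorem}

For constant $\eps$, these sizes cannot be improved. Arrange copies of $K_{\delta+1}$ in a ring, and join consecutive copies by $\lfloor\delta/2\rfloor$ edges, all with distinct ends. Then every joining edge lies in a non-trivial min-cut.

With Gabow's algorithm, Theorem~\ref{thm:contract} already gives a min-cut in deterministic $O(m\log n)$ time. Our second technical result removes the last logarithm.

\begin{theorem}\label{thm:multi}
Given a multigraph with $n$ vertices and $m$ edges and an integer $K\geq 1$, we can deterministically find a min-cut, or certify that $\lambda>K$, in $O(m+\min\{\lambda,K\}^2 n)$ time.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:contract} with $\eps=1$. If more than one vertex remains, apply Theorem~\ref{thm:multi} to the contracted graph with $K=\delta$. This takes $O(n+\delta^2\cdot n/\delta)=O(m)$ time. Return the smaller of the cut found, if any, and the cut around a vertex of degree $\delta$. Either some min-cut is trivial, or all min-cuts were preserved, so the answer is a min-cut.
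\end{proof}

\subsection{The overall algorithm}
\paragraph{Contracting a simple graph.}
We group the vertices into $O(n/\delta)$ stars, in the spirit of Matula's dominating sets \cite{Mat87} and the random star contraction of Apers et al.~\cite{AEG22}. A small cut may separate many leaves from their centers. However, if we make a constant number of attempts with disjoint sets of centers, then in one attempt this happens to only a small fraction of $\delta$ leaves. Such an error is small enough that a sparse certificate can safely merge stars until most vertices have many neighbors in a single merged set. (Certificates are used after a random contraction in \cite{GNT20}.) Each such vertex then follows its neighbors, and this brings the error down to $O(1)$ vertices. We remove the last errors by shaving, as in \cite{KT19}.

\paragraph{Min-cuts in multigraphs.}
Following Karger \cite{Kar00}, we look for a tree with at most two edges in a min-cut. We cannot afford to pack spanning trees, so we pack $O(\lambda)$ forests that span all edges outside a very small set $I$. For each forest, we then mark a few edges so that a min-cut crossing the forest at most twice can be moved onto marked edges. We contract the unmarked forest edges and recurse. The $O(\lambda)$ subproblems together have at most half as many edges as the original.

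The closest earlier work is that of Gholami and Hajiaghayi \cite{GH26}. They also stop before their forests span, and they have a linear-time search for cuts with two tree edges. Their algorithm is randomized, and it completes a forest to a spanning tree before searching. Our forests are never completed.

\subsection{Notations and tools}
A forest \emph{spans} an edge if it connects the ends of that edge. We write $\sd$ for symmetric difference. We use the following known results.

\begin{fact}[Nagamochi and Ibaraki \cite{NI92}]\label{fact:NI}
In $O(m+n)$ time, the edges of a multigraph can be partitioned into forests $\Phi_1,\Phi_2,\ldots$ such that each $\Phi_a$ spans all edges of the later forests.
\end{fact}

We call $\Phi_1\cup\dots\cup\Phi_K$ the \emph{$K$-certificate}. It has at most $Kn$ edges, and it contains at least $\min\{K,|\partial S|\}$ edges of every cut $S$. To \emph{$K$-reduce} a multigraph is to contract all edges outside its $K$-certificate. This leaves at most $Kn$ edges and preserves all cuts of size at most $K$.

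\begin{fact}[Nash-Williams \cite{NW61}, Tutte \cite{Tut61}]\label{fact:NW}
Every $2t$-edge-connected multigraph has $t$ edge-disjoint spanning trees.
\end{fact}

\begin{fact}[Margulis, Gabber and Galil; see {\cite[Section 8]{HLW06}}]\label{fact:exp}
For every perfect square $\ell$, we can construct in $O(\ell)$ time an $8$-regular multigraph on $\ell$ vertices, possibly with loops, in which every set $A$ of at most $\ell/2$ vertices has at least $2|A|/5$ edges leaving it.
\end{fact}

Fact~\ref{fact:exp} follows from the bound $5\sqrt2$ on the second eigenvalue, since $(8-5\sqrt2)/2>2/5$.

\begin{fact}\label{fact:ds}
After linear-time preprocessing of a rooted forest, we can do each of the following in constant amortized time:
\begin{itemize}
\item[(i)] find the lowest common ancestor (LCA) of two vertices \cite{HT84};
\item[(ii)] find a lightest edge on a path, if the edges were given in order of weight \cite{DLW14};
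\item[(iii)] retire an edge, or find the first edge above a vertex that is not retired \cite{GT85}.
\end{itemize}
\end{fact}

\subsection{Contents}
Section~\ref{sec:contract} proves Theorem~\ref{thm:contract}, and is not needed later. Section~\ref{sec:setup} reduces Theorem~\ref{thm:multi} to two propositions, which are proved in Sections~\ref{sec:forests} and~\ref{sec:marks}.

\section{Contracting a simple graph in linear time}\label{sec:contract}
Call a cut a \emph{target} if it is non-trivial and has size at most $\lambda+(1-\eps)\delta$. We will find a set $Z$ of $O(n/\eps)$ edges that contains the edges of every target, and contract all other edges.

This suffices for Theorem~\ref{thm:contract}. Indeed, $G-Z$ has at most $2n/\delta$ components with $\delta/2$ or more vertices. Since $G$ is simple, a vertex in any smaller component is incident to more than $\delta/2$ edges of $Z$. Hence there are at most $4|Z|/\delta$ smaller components.

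\subsection{Making the degrees nearly equal}
To find $Z$, we first replace $G$ by its $2\delta$-certificate. This does not change $\delta$, $\lambda$, the targets, or their edges, and $G$ now has at most $2\delta n$ edges. Fix the constants
\[b=256\qquad\text{and}\qquad \rho=256000.\]
If $\delta<\rho/4$ or $\eps\delta<4b$, then $Z$ can be the set of all edges. We assume from now on that neither holds.

Replace each vertex $u$ of degree $d(u)$ by $\lfloor d(u)/\delta\rfloor$ \emph{copies}, and distribute its edges so that each copy gets between $\delta$ and $2\delta$ of them. The result is a simple graph $H$ with $N\leq 4n$ vertices and the same edges as $G$. Call $S\subseteq V(H)$ \emph{small} if $|\partial S|\leq 2\delta$. Every target becomes a small set when each copy is put on the side of its original.

Consider a small set $S$ and a family of disjoint subsets of $V(H)$. A \emph{siding} of the family assigns each subset to one of the two sides, $S$ or its complement. A vertex is \emph{misplaced} if it lies in a subset that is assigned to the side not containing the vertex. Sidings appear only in the analysis.

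\subsection{Merging sets by votes}
Let $\ell$ be the largest perfect square not exceeding $\delta/4$. Then $\ell\geq\delta/16$.

\begin{lemma}\label{lem:vote}
Let $\cA$ be a family of disjoint subsets of $V(H)$, and let $M\geq1$ be an integer. Let $U$ be a set of vertices, each with a list of $\ell$ of its neighbors that lie in sets of $\cA$. In $O(\delta|U|+N)$ time, we can merge sets of $\cA$ so that:
\begin{itemize}
\item[(i)] All but at most $4000M|\cA|$ vertices of $U$ have more than half of their list in one merged set.
\item[(ii)] For every small set and every siding of $\cA$ with at most $M$ misplaced vertices, only sets assigned to the same side are merged.
\end{itemize}
\end{lemma}

\begin{proof}
For each $v\in U$, put a copy of the expander of Fact~\ref{fact:exp} on the entries of its list. View each expander edge as an edge between the sets of $\cA$ that contain its two entries. This gives a multigraph with vertex set $\cA$. We $48M\delta$-reduce it, and merge the sets that become identified.

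At most $48M\delta|\cA|$ expander edges now join different merged sets. If no merged set contains more than half of the list of $v$, then at least $\ell/5\geq\delta/80$ edges of its expander are among these. This proves (i).

For (ii), call an entry $u$ in the list of $v$ \emph{faulty} if $uv\in\partial S$ or $u$ is misplaced. There are at most $4\delta+2\delta M\leq 6M\delta$ faulty entries. The set containing any other entry is assigned to the side of $v$. So every expander edge between oppositely assigned sets has a faulty end, and there are at most $48M\delta$ such edges. The reduction contracts none of them.
\end{proof}

\subsection{From stars to clusters}
\begin{lemma}\label{lem:clusters}
In $O(\delta N)$ time, we can find $\rho$ partitions of $V(H)$, each into $O(N/\delta)$ parts, with the following property. For every small set, one of the partitions has a siding with at most $b$ misplaced vertices.
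\end{lemma}

\begin{proof}
We make $\rho$ \emph{attempts}, each producing one partition, whose parts we call \emph{clusters}. An attempt appoints some vertices as \emph{centers}. It begins by making every center of an earlier attempt a cluster of its own. Let $W$ always denote the set of vertices not yet in a cluster. As long as $|W|>128000\,b\rho N/\delta$, we perform the following \emph{round}.
\begin{enumerate}
\item Go through the vertices $v\in W$. If $v$ has at least $\delta/4$ neighbors in $W$ that are not yet in a star of this round, then these neighbors form a new \emph{star}, and $v$ is its center. The center does not count as a member of its star.
\item Each $v\in W$ now has fewer than $\delta/4$ neighbors that are in neither a cluster nor a star. So we can give it a list of $\ell$ neighbors that are all in clusters or all in stars. Put $v$ in $W_1$ in the first case and in $W_2$ in the second.
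\item Apply Lemma~\ref{lem:vote} to $W_1$ and the clusters, with $M=b$. Each vertex of $W_1$ with more than half of its list in one merged cluster joins that cluster.
\item Apply Lemma~\ref{lem:vote} to $W_2$ and the stars, with $M=\lfloor4\delta/\rho\rfloor$. For each merged set of stars, the vertices of $W_2$ with more than half of their list in it, if any, form a new cluster. Then discard the stars.
\end{enumerate}
When the rounds stop, each vertex left in $W$ becomes a cluster of its own.

\paragraph{Size and time.}
We claim that every round at least halves $|W|$. Assume this for all earlier rounds of all attempts. A round forms at most $4|W|/\delta$ stars, so no attempt has formed more than $8N/\delta$ stars. Each cluster can be charged to a distinct star of this or an earlier attempt, so there are at most $8\rho N/\delta$ clusters. By Lemma~\ref{lem:vote}(i), Step 3 leaves at most $4000b\cdot 8\rho N/\delta\leq|W|/4$ vertices of $W_1$ without a cluster. Step 4 leaves at most $4000\cdot(4\delta/\rho)\cdot(4|W|/\delta)=|W|/4$ vertices of $W_2$ without one. This proves the claim, and shows that each attempt ends with $O(N/\delta)$ clusters. A round takes $O(\delta|W|+N)=O(\delta|W|)$ time, so an attempt takes $O(\delta N)$ time.

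\paragraph{Misplaced vertices.}
Fix a small set $S$. The edges of $\partial S$ have at most $4\delta$ ends, and different attempts have disjoint sets of centers. So in some attempt, at most $4\delta/\rho$ of these ends are at centers. Consider this attempt. In each of its rounds, assigning every star to the side of its center misplaces at most $\lfloor4\delta/\rho\rfloor$ vertices.

Call a vertex \emph{bad} if at least $\delta/64$ of its edges are in $\partial S$. There are at most $b$ bad vertices. We show that the clusters always have a siding in which only bad vertices are misplaced. A cluster that is created as a single vertex at the start or the end of the attempt takes the side of that vertex.

Suppose such a siding exists before a round. By Lemma~\ref{lem:vote}(ii), Steps 3 and 4 only merge sets with the same side. Each merged set keeps that side, and a new cluster takes the side of its merged set of stars. Now let $v$ be a vertex that enters a cluster in this round. It has more than $\ell/2\geq\delta/32$ neighbors in the corresponding merged set. In both steps $M\leq\delta/64$, so at least $\delta/64$ of these neighbors lie on the side assigned to the set. If $v$ is misplaced, then its edges to them are all in $\partial S$, and $v$ is bad.
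\end{proof}

\subsection{Loose vertices}
For each partition from Lemma~\ref{lem:clusters}, we now choose $O(n/\eps)$ edges. They will contain $\partial S$ for every target $S$ for which this partition has a siding with at most $b$ misplaced vertices. The union of the $\rho$ edge sets is then the desired set $Z$. Fix the partition, such a target $S$, and such a siding.

Order the copies of each vertex of $G$, and add $\delta$ parallel edges between consecutive copies. The new edges do not cross $S$, and all degrees are at most $4\delta$. Hence at most $(2+4b)\delta$ edges join oppositely assigned clusters. Identify each cluster to one vertex, $(2+4b)\delta$-reduce the resulting multigraph, and merge the clusters that become identified. Only clusters with the same side are merged, so there are still at most $b$ misplaced copies. Moreover, only $O(n)$ edges of $H$ now join different clusters, and only $O(n/\delta)$ pairs of consecutive copies are in different clusters.

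Let $u$ be a vertex of $G$, and let $C$ be a cluster containing a copy of $u$. Let $E(u,C)$ be the set of edges of $H$ that have both ends in $C$ and one end at a copy of $u$. We call the pair $(u,C)$ \emph{loose} if $|E(u,C)|\leq 2\delta+b$ and at least one of the following holds:
\begin{itemize}
\item[(a)] $u$ has a copy outside $C$;
\item[(b)] all copies of $u$ are in $C$, and at least $\eps\delta/4$ edges of $u$ leave $C$.
\end{itemize}
We choose the edges between different clusters, and the edges of $E(u,C)$ for all loose pairs. There are $O(n/\delta)$ pairs satisfying (a) and $O(n/(\eps\delta))$ pairs satisfying (b). So we choose $O(n/\eps)$ edges, and we do so in $O(\delta n)$ time.

\begin{lemma}
Every edge of $\partial S$ is chosen.
\end{lemma}

\begin{proof}
Consider an edge of $\partial S$ with both ends in a cluster $C$. One of its ends is misplaced, say a copy of $u$. We show that $(u,C)$ is loose.

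All copies of $u$ in $C$ are misplaced. So an edge of $E(u,C)$ is in $\partial S$ unless its other end is misplaced too. Since $G$ is simple, this exception applies to at most $b$ edges. In particular, $|E(u,C)|\leq2\delta+b$.

Suppose that (a) fails, and let $x$ be the number of edges of $u$ that leave $C$. At most $x+b$ edges of $u$ are outside $\partial S$. Moving $u$ to the other side therefore reduces $|\partial S|$ by at least $\delta-2(x+b)$. Since $S$ is non-trivial, the result is still a cut, so the reduction is at most $(1-\eps)\delta$. Hence $x\geq\eps\delta/2-b\geq\eps\delta/4$, and (b) holds.
\end{proof}

Since $\delta n\leq 2m$, this completes the proof of Theorem~\ref{thm:contract}.

\section{The multigraph algorithm: the recursive set-up}\label{sec:setup}
From now on, $G$ is a multigraph. The algorithm rests on two propositions. The first provides forests that almost span the graph and share its edges evenly.

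\begin{proposition}\label{prop:forests}
Let $\eta\in(0,1]$ be a constant. Given an integer $t\geq1$ and a $t$-edge-connected multigraph with $m$ edges and at least two vertices, we can find in $O(tm)$ time a set $I$ of at most $\eta m/t^3$ edges and a family of $90t$ forests such that
\begin{itemize}
\item[(i)] each forest spans every edge outside $I$, and
\item[(ii)] each edge is in at most $234$ of the forests.
\end{itemize}
\end{proposition}

The second uses one such forest to shrink the graph.

\begin{proposition}\label{prop:marks}
We are given a connected multigraph with $n$ vertices and $m$ edges, an integer $k\geq1$, an edge set $I$, and a forest $T$ that spans every edge outside $I$. In $O(m+kn)$ time, we can mark $O(k|I|)$ edges of $T$ and output at most one cut, with the following guarantee. Suppose that some min-cut has size at most $k$ and contains at most two edges of $T$. Then either the output is a min-cut, or some min-cut contains no unmarked edge of $T$.
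\end{proposition}

\begin{lemma}\label{lem:search}
Let $G$ be $t$-edge-connected with $m$ edges, and let $k=\lfloor 1.1\,t\rfloor$. There is a procedure that runs in $O(tm)$ time and returns at most one cut of $G$. If $\lambda\leq k$, then it returns a min-cut.
\end{lemma}

\begin{proof}
If $G$ has only one vertex, we return nothing. Otherwise all degrees are at least $t$, so $tn\leq 2m$. Apply Proposition~\ref{prop:forests}. For each forest $T$, apply Proposition~\ref{prop:marks}, contract the unmarked edges of $T$, and $k$-reduce the result. Call the final graph $G_T$. It is again $t$-edge-connected, or a single vertex, and we recurse on it with the same $t$. We return the smallest cut found by Proposition~\ref{prop:marks} or by the recursive calls.

For correctness, suppose that $\lambda\leq k$, and fix a min-cut. On average, a forest of the family has at most
\[\frac{234\cdot 1.1\,t}{90\,t}=2.86<3\]
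edges in this cut, so some forest $T$ has at most two. For this $T$, either Proposition~\ref{prop:marks} outputs a min-cut, or $G_T$ preserves a min-cut. In the latter case, the recursive call finds one.

We now bound the time. If $I=\emptyset$, then every $T$ is a spanning tree without marks, and $G_T$ is a single vertex. Otherwise, $T$ has at most $|I|+1$ components, counting isolated vertices. Contracting its unmarked edges thus leaves $O(k|I|)$ vertices, and $G_T$ has $O(k^2|I|)$ edges. Together, the $90t$ graphs $G_T$ have $O(t^3|I|)$ edges, where the hidden constant does not depend on $\eta$. We fix $\eta$ so small that this total is at most $m/2$. Outside the recursive calls, we spend $O(tm)+90t\cdot O(m+kn)=O(tm)$ time. The total is therefore $O(tm)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:multi}]
Compute the forests of Fact~\ref{fact:NI} once, and set $t=1$. We maintain the invariant $t\leq\lambda$. While $t\leq K$, let $k=\lfloor1.1\,t\rfloor$ and apply Lemma~\ref{lem:search} to the $(k+1)$-certificate of $G$. This certificate is $t$-edge-connected, and its cuts of size at most $k$ are exactly those of $G$, with the same sizes. If we get a cut of size at most $k$, it is a min-cut and we stop. Otherwise $\lambda>k$, and we continue with $t=k+1$. Each iteration takes $O(t^2n)$ time, and $t$ grows geometrically without exceeding $\min\{\lambda,K\}$ in any iteration.
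\end{proof}

\section{Forests that almost span}\label{sec:forests}
In this section we prove Proposition~\ref{prop:forests}.

\subsection{An auction for disjoint forests}
We begin with an approximation algorithm for packing $t$ disjoint forests. It is an auction in which the forests bid for edges. Auctions and push-relabel methods of this kind are known for general matroids \cite{BT25,Qua24}. What matters here is a running time that grows only as $\sqrt t$. We get it by letting batches of forests share sparse certificates, as Karger and Levine \cite{KL98} did for batches of augmenting paths.

\begin{lemma}\label{lem:auction}
Given a multigraph with $n$ vertices and $m$ edges and integers $t,h\geq1$, we can find in $O(h^2\sqrt t\,(m+htn))$ time $t$ edge-disjoint forests whose total size is within $2m/h$ of the maximum.
\end{lemma}

\begin{proof}
Each edge $e$ has a \emph{price} $p(e)\in\{0,\ldots,h\}$. Initially all prices are $0$, and the forests $F_1,\ldots,F_t$ are empty. At all times, an edge of positive price belongs to exactly one forest, and an edge of price $0$ belongs to none. The \emph{weight} of $e$ for $F_j$ is $p(e)-1$ if $e\in F_j$, and $p(e)$ otherwise. For each $j$, we maintain the following invariant, where weights are those for $F_j$.
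\begin{quote}
($*$) For every $i$, the edges of $F_j$ of weight $i$ form a forest in the graph obtained by contracting all edges of weight less than $i$.
\end{quote}
In particular, $F_j$ is a forest.

In a \emph{turn} of $F_j$, we do the following for $i=0,\ldots,h-1$. In the contracted graph of ($*$), extend the weight-$i$ edges of $F_j$ to a maximal forest of weight-$i$ edges. Every added edge is moved to $F_j$ from its previous owner, if any, and its price goes up by one. Its weight for $F_j$ is thus unchanged, and ($*$) still holds for $F_j$. For any other forest, weights can only increase, and the edges that it keeps retain their weights. So ($*$) still holds for it too.

A \emph{pass} gives each forest one turn. We stop after the first pass with at most $m/h$ price increases. There are at most $hm$ increases in total, hence at most $h^2+1$ passes.

\paragraph{Quality.}
Let $E_{\leq i}$, $E_{=i}$, and $E_{>i}$ be the sets of edges with the indicated final prices. Let $\rank(E')$ be the size of a maximal forest in $E'$. Choose $i<h$ with $|E_{=i+1}|\leq m/h$.

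Just after the last turn of $F_j$, its edges of weight at most $i$ spanned all edges of weight at most $i$, and these included $E_{\leq i}$. So $F_j$ had at least $\rank(E_{\leq i})$ edges of price at most $i+1$. Each of them has since either kept its price or been taken away. At most $m/h$ edges were taken in the last pass, so
\[t\cdot\rank(E_{\leq i})\leq\sum_j|F_j\cap E_{\leq i+1}|+m/h.\]
Every edge of positive price has an owner, so
\[|E_{>i}|\leq\sum_j|F_j\cap E_{>i+1}|+m/h.\]
Any $t$ disjoint forests have total size at most $t\cdot\rank(E_{\leq i})+|E_{>i}|$, which is at most $\sum_j|F_j|+2m/h$.

\paragraph{Time.}
Split each pass into batches of at most $\beta=\lceil\sqrt t\rceil$ turns. At the start of a batch, for each $i<h$, apply Fact~\ref{fact:NI} to the edges of price $i$, obtaining forests $\Phi_{i,1},\Phi_{i,2},\ldots$. This takes $O(m+hn)$ time. If the $a$th turn of the batch belongs to $F_j$, we run it only on the \emph{working set} consisting of $F_j$ and all $\Phi_{i,a'}$ with $a'\leq a$.

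We claim that this is a valid turn for the whole graph. The earlier turns of the batch have changed prices only in forests $\Phi_{i,a'}$ with $a'<a$. So an edge of weight $i<h$ outside the working set had price $i$ at the start of the batch. It is therefore spanned by $\Phi_{i,a}$, whose edges still have price $i$ and hence weight at most $i$. Thus, for every $i<h$, the edges of weight at most $i$ define the same components in the working set as in the whole graph. This proves the claim.

The working set has $O(h\beta n)$ edges. With one graph search for each weight, the turn takes $O(h\beta n)$ time. A pass therefore takes $O(\sqrt t\,(m+hn)+th\beta n)=O(\sqrt t\,(m+htn))$ time.
\end{proof}

\subsection{Spanning all but a few edges}
Let $q=90$. In the rest of this section, $r$ ranges over $1,\ldots,q$ and $j$ ranges over $1,\ldots,t$.

The auction leaves a few edges for a later stage, and these edges may end up being used by both stages. To keep such double use rare, we run the auction $q$ times, each time without the edges set aside so far.

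\begin{lemma}\label{lem:level}
Let $G$ be $t$-edge-connected with $m$ edges and $n\geq2$ vertices, and let $h\geq1$ be an integer. In $O((h^3\sqrt t+t)m)$ time, we can find edge sets $\emptyset=I_0\subseteq I_1\subseteq\dots\subseteq I_q$ with $|I_q|\leq 2\cdot3^q m/h$ and forests $F_{r,j}$ such that, for every $r$:
\begin{itemize}
\item[(i)] Each $F_{r,j}$ avoids $I_{r-1}$ and spans every edge outside $I_r$.
\item[(ii)] An edge outside $I_r$ is in at most two of $F_{r,1},\ldots,F_{r,t}$, and any edge is in at most three.
\end{itemize}
\end{lemma}

\begin{proof}
Given $I_{r-1}$, take two copies of each edge of $G-I_{r-1}$ and apply Lemma~\ref{lem:auction}. This gives forests $F_{r,1},\ldots,F_{r,t}$ in $G-I_{r-1}$ that use each edge at most twice. By Fact~\ref{fact:NW}, $G$ with all edges doubled has $t$ disjoint spanning trees. So our forests have total size at least
\[t(n-1)-2|I_{r-1}|-4m/h.\]

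Now initialize $I_r$ to $I_{r-1}$. For $j=1,\ldots,t$, add edges from outside the current $I_r$ to $F_{r,j}$, keeping it a forest, until it spans all such edges. Then put the added edges in $I_r$. No edge is added twice, so (i) and (ii) hold. No forest has more than $n-1$ edges, so $|I_r|\leq 3|I_{r-1}|+4m/h$. This gives the bound on $|I_q|$. Since $tn\leq2m$, the auction takes $O(h^3\sqrt t\,m)$ time, and the additions take $O(tm)$ time.
\end{proof}

\subsection{Combining eighteen levels}
\begin{proof}[Proof of Proposition~\ref{prop:forests}]
Let $h=\lceil 2\cdot3^q(t^3/\eta)^{1/18}\rceil$. Then $h=O(t^{1/6})$, so Lemma~\ref{lem:level} takes $O(tm)$ time. We prove the following for $D=0,1,\ldots,18$ by induction. In $O(tm)$ time, we can find a set $I$ with $|I|\leq(2\cdot3^q/h)^Dm$ and forests $T_{r,j}$, each spanning every edge outside $I$, such that every edge $e$ satisfies
\begin{equation}\label{eq:excess}
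\sum_{r=1}^q\max\{0,\,L_r(e)-2\}\leq 3D.
\end{equation}
Here $L_r(e)$ is the number of forests among $T_{r,1},\ldots,T_{r,t}$ that contain $e$. For $D=18$, this gives $|I|\leq\eta m/t^3$, and each edge is in at most $2\cdot90+3\cdot18=234$ forests, as required.

If $D=0$ or the graph has a single vertex, let $I$ be the set of all edges and let the forests be empty. Otherwise, apply Lemma~\ref{lem:level} and contract all edges outside $I_q$. The resulting graph $G'$ is $t$-edge-connected or a single vertex, and it has at most $|I_q|$ edges. The statement for $D-1$ in $G'$ gives a set $I$ of the required size and forests $T'_{r,j}$, with counts $L'_r(e)$. We set $L'_r(e)=0$ if $e$ is not an edge of $G'$. Let $T_{r,j}$ be a maximal forest of $G$ contained in
\[F_{r,j}\cup(T'_{r,j}\cap I_r).\]

The ends of any edge outside $I$ are joined by a path consisting of edges of $T'_{r,j}$ and edges outside $I_q$. Each edge of this path either lies in $T'_{r,j}\cap I_r$, or lies outside $I_r$ and is spanned by $F_{r,j}$. So $T_{r,j}$ spans every edge outside $I$.

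If $e\notin I_r$, then $L_r(e)\leq2$. If $e\in I_{r-1}$, then $L_r(e)\leq L'_r(e)$. The remaining case $e\in I_r\setminus I_{r-1}$ occurs for at most one $r$, and then $L_r(e)\leq L'_r(e)+3$. So the sum in (\ref{eq:excess}) grows by at most $3$.
\end{proof}

\section{Cuts with at most two forest edges}\label{sec:marks}
In this section we prove Proposition~\ref{prop:marks}. We regard $T$ as containing all vertices, and we reserve the letters $e,f,g$ for edges of $T$.

\subsection{Chords, terminals, and segments}\label{sec:types}
The edges of $G$ outside $I$ are called \emph{chords}. A chord \emph{covers} the edges on the path of $T$ between its ends. Let $C(e)$ be the set of chords covering $e$. For a set $J$ of at most two edges of $T$, define its \emph{cost} by
\[\Delta(\emptyset)=0,\qquad\Delta(\{e\})=|C(e)|,\qquad\Delta(\{e,f\})=|C(e)\sd C(f)|.\]
We abbreviate the last of these to $\Delta(e,f)$. If $\partial S\cap T=J$, then $\partial S$ contains exactly $\Delta(J)$ chords.

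Removing two edges $e,f$ from the same tree leaves three components. We say that the vertices of the middle component are \emph{between} $e$ and $f$. A chord is in $C(e)\sd C(f)$ if and only if exactly one of its ends is between $e$ and $f$.

If $I=\emptyset$, then $T$ is a tree, and we root it anywhere. Otherwise, since $G$ is connected, every tree of $T$ contains an end of an edge of $I$, and we root the tree at such a vertex. The set $X$ of \emph{terminals} is the closure under LCA of the roots and the ends of the edges of $I$.

An edge of $T$ is a \emph{spine edge} if there is a terminal below it, and a \emph{twig} otherwise. The spine edges split into fewer than $|X|$ \emph{segments}, which are vertical paths that start and end at terminals and contain no other terminals. If $I=\emptyset$ there are no segments, and otherwise $|X|\leq4|I|$.

The \emph{type} of $J$ is the set of segments that contain exactly one edge of $J$. Suppose that $\partial S\cap T=J$ and that $J'$ has the same type as $J$. Let $S'$ be the vertex set that agrees with $S$ on the roots and has $\partial S'\cap T=J'$. Then $S'$ agrees with $S$ on all terminals, so it cuts the same edges of $I$. Hence
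\begin{equation}\label{eq:swap}
|\partial S'|=|\partial S|-\Delta(J)+\Delta(J').
\end{equation}
It therefore suffices to keep one cheapest set of each type. The difficulty is that there are about $|X|^2$ types, and we can only afford $O(k|X|)$ marks.

\subsection{Finding partners}
We call $f\neq e$ a \emph{partner} of $e$ if $\Delta(e,f)\leq k$ and $C(e)\cap C(f)\neq\emptyset$. A partner is \emph{best} within a set of edges if it minimizes $\Delta(e,f)$ there. We find partners by looking only at the outermost chords covering $e$, as is done for cuts of size three in \cite{GIK21,NRSS21}.

\begin{lemma}\label{lem:partners}
After $O(m+kn)$ preprocessing time, we can answer the following queries in $O(k)$ time each. Given $e$, find a best partner of $e$, if there is one, (a) among the twigs, (b) in a given segment, or (c) among the spine edges outside at most two given segments.
\end{lemma}

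\begin{proof}
We compute all values $|C(f)|$ with LCA queries and subtree sums, sort them by counting, and use them as the weights in Fact~\ref{fact:ds}(ii). We also number the vertices in preorder.

Removing $e$ splits its tree into two halves. Fix one half $A$, and represent each chord of $C(e)$ by its end in $A$. Ends are counted with multiplicity. Order $A$ by preorder if it is the lower half. If it is the upper half, use the cyclic preorder that starts just after the lower half. For an edge $f$ in $A$, let $A_f$ be the part of $A$ that $f$ separates from $e$. Then $A_f$ is an interval of the order. A chord of $C(e)$ covers $f$ exactly when its end lies in $A_f$. So if $\mu(f)$ is the number of ends outside $A_f$, then
\begin{equation}\label{eq:miss}
\Delta(e,f)=|C(f)|-|C(e)|+2\mu(f).
\end{equation}

Suppose that we have \emph{stored} $O(k)$ of the ends, sorted by preorder, including the first $k+1$ and the last $k+1$ in the order of $A$ (or all of them, if there are fewer). The ends outside $A_f$ form a prefix and a suffix of this order. Hence, if at most $k$ stored ends lie outside $A_f$, then all ends outside $A_f$ are stored. Moreover, if $f$ is a partner, then $\mu(f)\leq k$ and $A_f$ contains an end, so $A_f$ contains a stored end.

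Consider the subtree of $A$ that connects the stored ends and the end of $e$ in $A$. Using LCA queries, in $O(k)$ time we split it into $O(k)$ vertical paths, on each of which the number of stored ends outside $A_f$ is constant. We keep the paths where this number is at most $k$. On these paths the number equals $\mu(f)$, and every edge shares a chord with $e$. The kept paths contain all partners of $e$ in $A$.

A vertical path consists of spine edges followed by twigs, and segments are vertical paths. So with LCA queries, we can restrict each kept path to the edges allowed by the query, leaving $O(1)$ vertical paths. By (\ref{eq:miss}), the best edge on each of them is a lightest one. We take the best of these over both halves, and return it if its cost is at most $k$.

It remains to store the ends. Divide the ends of the chords in $C(e)$ into three groups: those before, within, and after the lower half in preorder. It suffices to store the first $k+1$ and the last $k+1$ of each group. For a fixed chord end and a fixed group, the edges $e$ for which the end belongs to that group form a vertical path, possibly empty, from an end of the chord up to the LCA of its two ends.

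To find the first $k+1$ ends of one group for all $e$, we process all chord ends in preorder. We append each end to the list of every edge on its path that is not retired, and retire an edge when its list has $k+1$ entries. By Fact~\ref{fact:ds}(iii), this takes $O(m+kn)$ time. The last $k+1$ ends are found by processing the ends in reverse order.
\end{proof}

\subsection{The marking rules}
We make $O(1)$ queries for each edge of $T$, so the steps below take $O(m+kn)$ time in total.

\paragraph{The empty type.}
A nonempty set $J$ of empty type consists of one twig, two twigs, or two edges of the same segment. It defines a cut of size $\Delta(J)$, namely the set of vertices whose path to the root contains an odd number of edges of $J$. This set contains no terminal. We consider the following candidates:
\begin{itemize}
\item each twig alone, and together with a best partner among the twigs;
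\item each spine edge together with a best partner in its own segment;
\item in each segment, two edges $e,f$ with the smallest values of $|C(e)|$ and $|C(f)|$.
\end{itemize}
A candidate of the last kind is valued at the upper bound $|C(e)|+|C(f)|$ on its cost, and the others are valued at their cost. We output the cut defined by a candidate of least value.

This cut has size at most $\Delta(J)$ for every nonempty $J$ of empty type with $\Delta(J)\leq k$. Indeed, the only such sets not handled directly are pairs that share no chord. Two such twigs cost at least as much as one of them alone. Two such edges in one segment cost at least the value of a candidate of the last kind.

\paragraph{Types with one segment.}
For each segment $P$, consider all sets $\{e\}$ with $e\in P$, and all sets $\{e,f\}$ where $e\in P$ and $f$ is a best partner of $e$ among the twigs. Mark the edges of a cheapest one. A twig that shares no chord with $e$ cannot lower the cost. So the marked set is at least as cheap as every set of type $\{P\}$ with cost at most $k$.

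\paragraph{Types with two segments.}
The \emph{interior} of a segment $P$ is the set of vertices between its first and last edges. It is empty if $P$ has only one edge. Interiors of different segments are disjoint. A chord is \emph{external} to $P$ if exactly one of its ends is in the interior of $P$. Two edges of $P$ belong to the same \emph{run} if no external chord has an end between them. Runs are subpaths of $P$. We find them all in linear time by mapping each vertex to its nearest ancestor on a segment. The \emph{representative} of a run is an edge $e$ in it with the smallest $|C(e)|$.

Let $e,e'$ be in the same run of $P$, and let $f$ be a spine edge outside $P$. Every chord of $C(e)\sd C(e')$ has both ends in the interior of $P$, so it does not cover $f$. Hence
\begin{equation}\label{eq:run}
\Delta(e,f)-\Delta(e',f)=|C(e)|-|C(e')|.
\end{equation}

Call a representative $e$ \emph{thin} if $|C(e)|\leq k$, and \emph{thick} otherwise. We apply three rules.
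\begin{enumerate}
\item Mark every thin representative.
\item Mark every thick representative that has partners in at least two segments other than its own.
\item For each ordered pair $(P,Q)$ of distinct segments, consider the thick representatives in $P$ for which $Q$ is the only segment other than $P$ that contains a partner. If there are any, choose one whose best partner in $Q$ gives the least cost. Mark it and this partner.
\end{enumerate}
Two queries of kind (c) for each thick representative suffice to apply these rules.

\begin{lemma}\label{lem:pairs}
Let $e\in P$ and $f\in Q$ lie in distinct segments, with $\Delta(e,f)\leq k$. Then there are marked edges $e'\in P$ and $f'\in Q$ with $\Delta(e',f')\leq\Delta(e,f)$.
\end{lemma}

\begin{proof}
By (\ref{eq:run}), we may replace first $e$ and then $f$ by its representative. If both are marked by Rules 1 and 2, we are done. Otherwise one of them, say $e$, is thick and has partners in at most one segment other than $P$. Since $|C(e)|>k\geq\Delta(e,f)$, the edges $e$ and $f$ share a chord, so $f$ is a partner of $e$. Thus $e$ is considered by Rule 3 for $(P,Q)$.
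\end{proof}

We can now verify the guarantee of Proposition~\ref{prop:marks}. Let $S$ be a min-cut of size at most $k$ such that $J=\partial S\cap T$ has at most two edges. Then $\Delta(J)\leq k$.

If all terminals are on the same side of $S$, then $J$ is nonempty and has empty type. In this case our output is a min-cut.

Otherwise, there is a set $J'$ of marked edges with the same type as $J$ and with $\Delta(J')\leq\Delta(J)$. For the empty type, we take $J'=\emptyset$. The corresponding set $S'$ separates two terminals, so it is a cut, and by (\ref{eq:swap}) it is a min-cut. It contains no unmarked edge of $T$.

\subsection{Counting the marks}
Types with one segment contribute at most two marks per segment. If $e$ and $e'$ are the first and last thin representatives of a segment, then every external chord with an end between them belongs to $C(e)\sd C(e')$. This set has at most $2k$ chords, so Rule 1 contributes at most $2k+1$ marks per segment.

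Call a thick representative \emph{selected} if it is marked by Rule 2 or chosen by Rule 3. Each selected edge accounts for at most two marks. The following lemma therefore completes the proof. Its random sample, in the style of Clarkson and Shor \cite{CS89}, is used only in the analysis.

\begin{lemma}\label{lem:count}
There are $O(k|X|)$ selected edges.
\end{lemma}

\begin{proof}
Give each selected edge one or two \emph{witnesses}. Under Rule 2, these are two partners in distinct segments other than its own. Under Rule 3, the witness is its marked partner.

\paragraph{Sampling.}
List the selected edges of each segment in order as $e_1,e_2,\ldots$, and call $e_{4k+1},e_{8k+1},\ldots$ \emph{probes}. It suffices to show that there are $O(|X|)$ probes.

Let $e_i$ be a probe. Let $Y$ be the union of the sets $C(e_i)\sd C(f)$ over its witnesses $f$, so $|Y|\leq2k$. Distinct selected edges lie in distinct runs, so at least $4k$ external chords have an end between $e_{i-4k}$ and $e_i$. Let $Y'$ be the set of those that are not in $Y$, so $|Y'|\geq2k$.

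Let $B$ contain each chord independently with probability $1/(4k)$. The probe \emph{survives} if $B$ avoids $Y$ and meets $Y'$. This happens with probability at least $\frac12(1-\exp(-1/2))>1/6$. Fix a set $B$ for which at least a sixth of the probes survive.

Define the \emph{signature} of an edge $e$ to be $C(e)\cap B$. A survivor has the same signature as its witnesses. For any two survivors in one segment, some external chord in $B$ has an end between them, so their signatures differ. In particular, at most $|X|$ survivors have an empty signature.

\paragraph{Few pairs of segments are neighbors.}
For each nonempty signature $\Sigma$, pick one edge with this signature from every segment that has one. The picked edges all lie on the path covered by any one chord of $\Sigma$. If two of them, $g$ and $g'$, are consecutive along this path, then we call their segments \emph{neighbors for $\Sigma$}, and we call the set of vertices between $g$ and $g'$ a \emph{gap} of $\Sigma$.

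Two vertex sets in one tree \emph{cross} if they divide its vertices into four nonempty parts. We claim that no two gaps cross. Gaps of the same signature are disjoint. So consider a gap $U$ of $\Sigma$ between $g$ and $g'$, and a gap $U'$ of $\Sigma'$ between $f$ and $f'$, and suppose that they cross.

Add the chords of $B$ within this tree to the tree as new edges. In the resulting graph, only $g$ and $g'$ leave $U$, and only $f$ and $f'$ leave $U'$. The set $U$ is connected. So is its complement, because a chord of $\Sigma$ joins the two outer components. Both are split by $U'$, so one of $f,f'$ lies inside $U$ and the other lies inside the complement. Every chord covering $f$ and $f'$ therefore covers $g$ or $g'$. Hence $\Sigma'\subseteq\Sigma$, and by symmetry $\Sigma'=\Sigma$. This is a contradiction, and the claim follows.

Restricted to the $x$ terminals of one tree, the gaps thus define a cross-free family of bipartitions. Such a family has at most $2x$ distinct members. The bipartition defined by a gap determines the two neighboring segments, since they are the only segments whose end terminals it separates. So at most $2|X|$ unordered pairs of segments are neighbors for some signature.

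\paragraph{Each pair accounts for few survivors.}
Consider a survivor in a segment $P$ with a nonempty signature. It has a witness in another segment, so $P$ has a neighbor $Q$ for this signature. Charge the survivor to $(P,Q)$. We claim that each ordered pair is charged at most three times.

Suppose that survivors $e',e,e''$ are charged to $(P,Q)$ and occur in this order along $P$. Their signatures occur in $Q$, say at $f',f,f''$. Some external chord $c'\in B$ of $P$ has an end between $e'$ and $e$. It covers exactly one of $e'$ and $e$, and hence exactly one of $f'$ and $f$. So its other end lies in the interior of $Q$. In the same way, some chord $c''\in B$ has one end between $e$ and $e''$ and the other in the interior of $Q$.

The ends of $c'$ and $c''$ in the interior of $P$ are on opposite sides of $e$, and their other ends are on the same side of $e$. So exactly one of them covers $e$. On the other hand, both join the interiors of $P$ and $Q$, so every spine edge outside $P$ and $Q$ is covered by both or by neither. Hence no such edge has the signature of $e$, and all witnesses of $e$ lie in $Q$. This means that $e$ is the one edge chosen by Rule 3 for $(P,Q)$.

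Apart from the first and the last, there is thus at most one survivor charged to $(P,Q)$, as claimed. Altogether there are at most $|X|+3\cdot4|X|$ survivors, and hence $O(|X|)$ probes.
\end{proof}

This proves Proposition~\ref{prop:marks}, and with it Theorems~\ref{thm:multi} and~\ref{thm:main}.

\begin{thebibliography}{99}

\bibitem{AEG22}
S.~Apers, Y.~Efron, P.~Gawrychowski, T.~Lee, S.~Mukhopadhyay, and D.~Nanongkai.
Cut query algorithms with star contraction.
In \emph{Proc. 63rd FOCS}, pages 507--518, 2022.

\bibitem{BT25}
J.~Blikstad and T.-W. Tu.
Efficient matroid intersection via a batch-update auction algorithm.
In \emph{Proc. SOSA}, 2025.

\bibitem{CS89}
K.~L. Clarkson and P.~W. Shor.
Applications of random sampling in computational geometry, II.
\emph{Discrete Comput. Geom.}, 4:387--421, 1989.

\bibitem{DLW14}
E.~D. Demaine, G.~M. Landau, and O.~Weimann.
On Cartesian trees and range minimum queries.
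\emph{Algorithmica}, 68(3):610--625, 2014.

\bibitem{Gab95}
H.~N. Gabow.
A matroid approach to finding edge connectivity and packing arborescences.
\emph{J. Comput. Syst. Sci.}, 50:259--273, 1995. Announced at STOC'91.

\bibitem{GT85}
H.~N. Gabow and R.~E. Tarjan.
A linear-time algorithm for a special case of disjoint set union.
\emph{J. Comput. Syst. Sci.}, 30(2):209--221, 1985.

\bibitem{GMW20}
P.~Gawrychowski, S.~Mozes, and O.~Weimann.
Minimum cut in $O(m\log^2 n)$ time.
In \emph{Proc. 47th ICALP}, 2020.

\bibitem{GIK21}
L.~Georgiadis, G.~F. Italiano, and E.~Kosinas.
Computing the 4-edge-connected components of a graph in linear time.
In \emph{Proc. 29th ESA}, 2021.

\bibitem{GNT20}
M.~Ghaffari, K.~Nowicki, and M.~Thorup.
Faster algorithms for edge connectivity via random 2-out contractions.
In \emph{Proc. 31st SODA}, 2020.

\bibitem{GH26}
I.~Gholami and M.~Hajiaghayi.
Linear single-source shortest path and minimum cut, almost.
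arXiv:2611.34911, 2026. Also listed as \emph{Linear minimum cut and near-linear single-source shortest paths}. The bounds quoted here are from the version with the former title.

\bibitem{HT84}
D.~Harel and R.~E. Tarjan.
Fast algorithms for finding nearest common ancestors.
\emph{SIAM J. Comput.}, 13(2):338--355, 1984.

\bibitem{HLRW24}
M.~Henzinger, J.~Li, S.~Rao, and D.~Wang.
Deterministic near-linear time minimum cut in weighted graphs.
In \emph{Proc. 35th SODA}, pages 3089--3139, 2024.

\bibitem{HRW20}
M.~Henzinger, S.~Rao, and D.~Wang.
Local flow partitioning for faster edge connectivity.
\emph{SIAM J. Comput.}, 49(1):1--36, 2020. Announced at SODA'17.

\bibitem{HLW06}
S.~Hoory, N.~Linial, and A.~Wigderson.
Expander graphs and their applications.
\emph{Bull. Amer. Math. Soc.}, 43(4):439--561, 2006.

\bibitem{Kar00}
D.~R. Karger.
Minimum cuts in near-linear time.
\emph{J. ACM}, 47(1):46--76, 2000.

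\bibitem{KL98}
D.~R. Karger and M.~S. Levine.
Finding maximum flows in undirected graphs seems easier than bipartite matching.
In \emph{Proc. 30th STOC}, 1998.

\bibitem{KT19}
K.~Kawarabayashi and M.~Thorup.
Deterministic edge connectivity in near-linear time.
\emph{J. ACM}, 66(1), 2019. Announced at STOC'15. Theorem numbers refer to arXiv:1411.5123.

\bibitem{Kor25}
T.~Korhonen.
Linear-time algorithms for $k$-edge-connected components, $k$-lean tree decompositions, and more.
In \emph{Proc. 57th STOC}, 2025.

\bibitem{Li21}
J.~Li.
Deterministic mincut in almost-linear time.
In \emph{Proc. 53rd STOC}, pages 384--395, 2021.

\bibitem{LST21}
O.-H.~S. Lo, J.~M. Schmidt, and M.~Thorup.
Compact cactus representations of all non-trivial min-cuts.
\emph{Discrete Appl. Math.}, 303:296--304, 2021.

\bibitem{Mat87}
D.~W. Matula.
Determining edge connectivity in $O(nm)$.
In \emph{Proc. 28th FOCS}, pages 249--251, 1987.

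\bibitem{NRSS21}
W.~Nadara, M.~Radecki, M.~Smulewicz, and M.~Soko{\l}owski.
Determining 4-edge-connected components in linear time.
In \emph{Proc. 29th ESA}, 2021.

\bibitem{NI92}
H.~Nagamochi and T.~Ibaraki.
A linear-time algorithm for finding a sparse $k$-connected spanning subgraph of a $k$-connected graph.
\emph{Algorithmica}, 7:583--596, 1992.

\bibitem{NW61}
C.~St.~J.~A. Nash-Williams.
Edge-disjoint spanning trees of finite graphs.
\emph{J. London Math. Soc.}, 36:445--450, 1961.

\bibitem{Qua24}
K.~Quanrud.
Faster exact and approximation algorithms for packing and covering matroids via push-relabel.
In \emph{Proc. 35th SODA}, 2024.

\bibitem{Sar21}
T.~Saranurak.
A simple deterministic algorithm for edge connectivity.
In \emph{Proc. SOSA}, 2021.

\bibitem{Tut61}
W.~T. Tutte.
On the problem of decomposing a graph into $n$ connected factors.
\emph{J. London Math. Soc.}, 36:221--230, 1961.

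\end{thebibliography}
\end{document}
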